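\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H^2}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lcm}{lcm}

\title{Ehrenpreis Covers of Every Large Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Ehrenpreis conjecture, proved by Kahn and Markovi\'c, says that any two
closed hyperbolic surfaces have finite covers that are almost conformally
equivalent. The known proofs supply such covers in the multiples of a single
degree, whose prime factors they do not control. We ask in which degrees these
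covers exist, and answer the question up to finitely many exceptions: the Euler
characteristic is the only obstruction. Given $K>1$ and closed hyperbolic
surfaces of genera $g_1,\dots,g_k$, we construct connected, pairwise
$K$-quasiconformal covers in \emph{every} sufficiently large genus $g$ such
that each $g_i-1$ divides $g-1$. In particular, two surfaces of the same genus
have $K$-quasiconformal covers of every large degree. The proof fills the gaps
between the multiples of a Kahn--Markovi\'c collection of pants by adding a
signed collection of the least possible total area.
\end{abstract}

\section{Introduction}

Two closed hyperbolic surfaces usually have no common finite cover.
Ehrenpreis~\cite{Ehr70} conjectured that they always come arbitrarily close to
having one: for every $K>1$, some finite cover of the first should admit a
$K$-quasiconformal homeomorphism onto some finite cover of the second. Kahn and
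Markovi\'c~\cite{KM15} proved the conjecture by assembling covers from immersed
pairs of pants, and Luo~\cite{Luo26} recently bounded the least degree that is
needed.

These theorems say little about which degrees occur. Let $X$ and $Y$ have the
same genus, and let $D_d(X,Y)$ be the least Teichm\"uller distance, in moduli
space, between a connected $d$-sheeted cover of $X$ and one of $Y$. The theorem
of Kahn and Markovi\'c is the statement
\[
 \liminf_{d\to\infty} D_d(X,Y)=0 .
\]
Quasiconformal maps lift to covers, so a degree that works for a given $K$ can
be replaced by any of its multiples. The first such degree, however, is found
by clearing denominators in a large linear system and then passing to a common
cover of two auxiliary surfaces. Neither step controls its prime factors. To
our knowledge it was not even known whether the degree can be odd.

This leaves a natural question. Is the lower limit above a limit? Or can an
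arithmetic obstruction keep the covers of $X$ away from those of $Y$ in
infinitely many degrees, for instance in all prime degrees? We show that there
is no such obstruction.

\subsection{Our Results and Techniques}

All closed surfaces and all covers below are connected and oriented, and covers
are unbranched. A cover of degree $d$ of a surface of genus $g$ has genus
$d(g-1)+1$. Hence surfaces of genera $g_1,\dots,g_k$ can all have covers of
genus $n+1$ only when $n$ is divisible by
\[
 m=\lcm(g_1-1,\dots,g_k-1).
\]
Our main theorem is the converse for large $n$.

\begin{theorem}\label{thm:main}
Let $X_1,\dots,X_k$ be closed hyperbolic surfaces of genera $g_1,\dots,g_k$,
and let $K>1$. For every sufficiently large multiple $n$ of $m$ there is a
closed hyperbolic surface $S$ of genus $n+1$ such that, for each $i$,
\begin{enumerate}
\item $X_i$ has a cover $X_i'$ of degree exactly $n/(g_i-1)$, and
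\item there is a $K$-quasiconformal homeomorphism $X_i'\to S$.
\end{enumerate}
\end{theorem}

Thus $D_d(X,Y)\to0$ as $d$ runs through all integers. Taking $d$ prime gives
Ehrenpreis covers with no intermediate covers. We do not estimate how large $n$
must be.

We build all $k$ covers at once, so that we never have to pass to a common
cover. The building blocks are \emph{tiles}, each consisting of one pair of
pants from every $X_i$. The work of Kahn and Markovi\'c gives a positive
collection $\mu$ of tiles that can be glued up with room to spare. We find a
signed collection of tiles, the \emph{increment}, that satisfies the linear
gluing equations and changes the genus by exactly $m$. A large multiple of
$\mu$ absorbs a bounded number of increments, and this reaches every large
admissible genus.

The main work is to show that the increment exists over $\Z$. The possible
obstructions are functions on closed geodesics, with values in an arbitrary
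abelian group, whose sum over the cuffs of a good pair of pants is constant. We
show that such a function defines a covering space of $T^1X\times T^1X$, and
that the monodromy of this covering determines the function up to a constant on
the geodesics we need. The only obstruction left is the order $2g-2$ of the
fiber in $H_1(T^1X;\Z)$.

Since Theorem~\ref{thm:main} handles many surfaces together, it also gives a
statement that is uniform over moduli space.

\begin{theorem}\label{thm:compact}
Let $\mathcal K$ be a compact subset of the moduli space of genus $g\ge2$, and
let $K>1$. For every sufficiently large $d$ there is a closed hyperbolic
surface $S$ such that every $X\in\mathcal K$ has a cover of degree $d$ that is
$K$-quasiconformal to $S$.
\end{theorem}

Section~\ref{sec:applications} proves this and extends
Theorem~\ref{thm:main} to Fuchsian groups with torsion.

\subsection{Related Work}

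The closest earlier work is that of Kahn and Markovi\'c~\cite{KM12,KM15}, which
develops Bowen's idea~\cite{Bow04} of building covers from immersed pants. We
use two of their results, stated in Section~\ref{sec:prelims}, and their device
of a ``third connection''. Their good pants homology has rational coefficients,
so it does not detect divisibility. Luo~\cite{Luo26} proved that distance
$\eta$ is reached in some degree polynomial in $1/\eta$. That result concerns
the first degree that works, while ours concerns all large degrees, and neither
implies the other.

Integral questions have been studied for closed hyperbolic $3$-manifolds. Liu
and Markovi\'c~\cite{LM15} identified the integral good pants homology with the
first homology of the frame bundle, and Liu~\cite{Liu19} constructed
quasi-Fuchsian subsurfaces of odd Euler characteristic. Our
Lemma~\ref{lem:cohomology} is a two-dimensional counterpart of the theorem of
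Liu and Markovi\'c, which we prove directly in the form needed here. Two further
ideas come from~\cite{LM15}: absorbing a given collection of pants into a large,
evenly distributed one, and joining components by regluing them crosswise
(``hybriding''). Taking products of local pieces is familiar from Leighton's
theorem on common covers of graphs~\cite{Lei82}.

\section{Preliminaries: Good Pants and Their Feet}\label{sec:prelims}

In this section $X=\Lambda\backslash\Hy$ is a closed hyperbolic surface of genus
$g$. We refer to~\cite{Bus92} for hyperbolic trigonometry.

\medskip\noindent{\bf The unit tangent bundle:} Put $G=\mathrm{PSL}_2(\R)$ and
$W=T^1X=\Lambda\backslash G$. The geodesic flow is right multiplication by
$a_t=\mathrm{diag}(e^{t/2},e^{-t/2})$. Turning a vector left by $\pi/2$ is right
multiplication by an element $r$ of order $4$ whose entries are
$\pm1/\sqrt2$. We write $-x=xr^2$. We use the Sasaki metric, which is left
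invariant, is invariant under right multiplication by $r$, and gives the flow
unit speed. Let $B_\delta$ be the open $\delta$-ball about $1\in G$. Since the
flow is mixing and $W$ is compact, for every $\delta>0$ and all sufficiently
large $t$,
\begin{equation}\label{eq:mixing}
 y\in x\,B_\delta\, a_t\, B_\delta\qquad\text{for all }x,y\in W .
\end{equation}

\medskip\noindent{\bf Curves and pants:} A \emph{curve} is an oriented closed
geodesic, not necessarily primitive. For a curve $\gamma$, let $\bar\gamma$ be
its reverse, let $O(\gamma)\subset W$ be the circle of its unit tangent vectors
with the arclength metric, and let $[\gamma]\in H_1(W;\Z)$ be the class of its
tangent lift.

A \emph{pair of pants in $X$} is a hyperbolic pair of pants with geodesic
boundary together with a local isometry to $X$, taken up to isomorphism. Its
three \emph{cuffs} are oriented so that the pants lie on their left. The
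\emph{seams} are the shortest arcs joining two different cuffs. Each cuff meets
two seams, at antipodal points, and its unit tangent vectors there are its two
\emph{feet}. If $f\in H_1(W;\Z)$ is the class of a counterclockwise fiber and
$\gamma_1,\gamma_2,\gamma_3$ are the cuffs of a pair of pants in $X$, then
\begin{equation}\label{eq:topology}
 (2g-2)f=0,\qquad [\gamma_1]+[\gamma_2]+[\gamma_3]=-f,\qquad
 [\bar\gamma]=-[\gamma].
\end{equation}
The first two identities follow from the Poincar\'e--Hopf theorem. The third
holds because $x\mapsto-x$ is homotopic to the identity.

Given $\varepsilon\in(0,1)$ and $R$, a curve is \emph{good} if its half-length
lies in $[R-\varepsilon,R+\varepsilon]$, and a pair of pants is good if its
cuffs are. Good curves and good pants form finite sets $\Gamma(X)$ and
$\Pi(X)$.

\medskip\noindent{\bf Uniform measures:} Give a product of circles the maximum
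metric and the Haar probability measure $\lambda$. Write $N_\rho(A)$ for the
closed $\rho$-neighborhood of $A$, and $|\nu|$ for the total mass of $\nu$.

\begin{definition}
A finitely supported measure $\nu\ge0$ on a product of circles is
\emph{$\rho$-uniform} if $\nu(A)\le|\nu|\,\lambda(N_\rho(A))$ for every finite
set $A$.
\end{definition}

By the max-flow min-cut theorem, this holds exactly when $\nu$ can be
transported onto $|\nu|\lambda$ with no mass moving farther than $\rho$. In
particular, a product of $\rho$-uniform measures is $\rho$-uniform.

\medskip\noindent{\bf Kahn--Markovi\'c:} Consider a cuff in a pants
decomposition of a closed hyperbolic surface. Its \emph{shear} is the signed
distance from a foot of the pants on one side to a foot of the pants on the
other, measured in the boundary orientation of the first side. It is defined
modulo the half-length and does not depend on which side comes first. (The
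opposite sign convention gives the mirror image of the next statement.)

\begin{theorem}[{\cite[Theorem 2.1]{KM15}, proved in~\cite{KM12}}]
\label{thm:KMshape}
For every $K>1$ there is $\varepsilon\in(0,1)$ such that the following holds for
all large $R$. Suppose a closed hyperbolic surface has a pants decomposition
with all half-lengths within $\varepsilon$ of $R$ and all shears within
$\varepsilon/R$ of $1$. Then it admits a $K$-quasiconformal homeomorphism,
respecting the pants decompositions up to isotopy, onto a surface with all
half-lengths equal to $R$ and all shears equal to $1$.
\end{theorem}

Given weights $\mu$ on $\Pi(X)$ and a good curve $\gamma$, define a measure
$\nu_\gamma$ on $O(\gamma)$ as follows: for every $P\in\Pi(X)$ and every cuff of
$P$ that maps to $\gamma$, put mass $\mu(P)$ at each of its two feet.

\begin{theorem}[{\cite[Theorem 2.3 and its proof in Section 3]{KM15}}]
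\label{thm:KMweights}
Fix $X$ and $\varepsilon$. For all large $R$ there are weights
$\mu:\Pi(X)\to\Z_{>0}$ such that, for every good curve $\gamma$, the measure
$\nu_\gamma$ is $R^{-2}$-uniform and $|\nu_\gamma|=|\nu_{\bar\gamma}|$.
\end{theorem}

We use the fact that \emph{every} good pair of pants has positive weight. This
comes from the proof in~\cite{KM15}: the weights are the counting measure on
$\Pi(X)$, given by the Equidistribution Theorem there, plus a rational term from
the Correction Theorem that is exponentially small on each pair of pants. We
have cleared denominators. The error in~\cite{KM15} is exponentially small in
$R$ and is stated on the cuff modulo its half-turn. Lifting to the cuff and
projecting to $O(\gamma)$ gives the version above.

\section{Construction and First Properties}\label{sec:construction}

Fix $X_1,\dots,X_k$ and $K$. We may assume $K\le2$. Take $\varepsilon$ from
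Theorem~\ref{thm:KMshape}, fix $R$ sufficiently large in terms of these data,
and put $\rho=R^{-2}$. In particular we require that $60\rho\le\varepsilon/R$
and that every closed geodesic in every $X_i$ be longer than $9\rho$. From then
on only $n$ varies.

A \emph{tile} is a tuple $T=(P_1,\dots,P_k)$ with $P_i\in\Pi(X_i)$, together with
a numbering of the cuffs of each $P_i$ by $\Z/3$. All six numberings of each
$P_i$ are allowed. The \emph{marked} foot of cuff $j$ is the one on the seam
leading to cuff $j+1$. The $k$ cuffs numbered $j$ form the $j$th \emph{port} of
$T$. They give it a \emph{label}
\[
 c_j(T)\in\cC=\Gamma(X_1)\times\dots\times\Gamma(X_k).
\]
For $c=(\gamma_1,\dots,\gamma_k)$, put
$\bar c=(\bar\gamma_1,\dots,\bar\gamma_k)$ and $O(c)=\prod_iO(\gamma_i)$. The
$k$ marked feet of a port labeled $c$ form a point of $O(c)$, which we call the
foot of the port.

Let $\cT$ be the finite set of tiles. Define homomorphisms between the free
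abelian groups $\Z\cT\to\Z\cC$ by
\[
 \partial T=\sum_j c_j(T),\qquad \bar\partial T=\sum_j\overline{c_j(T)},
\]
and write $|Y|$ for the sum of the coefficients of $Y\in\Z\cT$. Call two good
curves \emph{adjacent} if they are two of the three cuffs of a good pair of
pants. The construction needs two facts, both proved in
Section~\ref{sec:integral}.

\begin{lemma}\label{lem:walks}
Each $\Gamma(X_i)$ is nonempty, every good curve is a cuff of a good pair of
pants, and any two curves in $\Gamma(X_i)$ are joined by walks of every
sufficiently large length in the adjacency graph.
\end{lemma}

\begin{theorem}[The increment]\label{thm:increment}
There are $Z^\circ,Z^\bullet\in\Z\cT$ with
$\partial Z^\circ=\bar\partial Z^\bullet$ and $|Z^\circ|=|Z^\bullet|=m$.
\end{theorem}

Let $\mu_i$ be the weights of Theorem~\ref{thm:KMweights} for $X_i$, and let
$\mu\in\Z\cT$ have coefficients $\mu(T)=m\prod_i\mu_i(P_i)$. Since $m$ divides
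$|\mu|$, every multiple $n$ of $m$ can be written as
\[
 n=N|\mu|+qm,\qquad 0\le q<|\mu|/m .
\]
As $n$ grows, $N$ tends to infinity and $q$ stays bounded. For large $n$ we
proceed as follows.

\begin{enumerate}
\item {\bf Choosing the tiles.} Take white tiles with multiplicities
$Y^\circ=N\mu+qZ^\circ$ and black tiles with multiplicities
$Y^\bullet=N\mu+qZ^\bullet$. There are $n$ of each color.

\item {\bf Matching the ports.} For each $c$, match the white ports labeled $c$
with the black ports labeled $\bar c$. If a matched pair has white foot $x$ and
black foot $y$, its \emph{error} is the distance in $O(c)$ from $x$ to
$(-y)a_{-1}$, where both operations act coordinatewise. Choose the matching so
that all errors are at most $6\rho$. The tiles and the matched pairs form a
cubic bipartite multigraph $H$.

\item {\bf Merging the components.} Modify the matching so that $H$ becomes
connected and all errors remain at most $60\rho$.

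\item {\bf Gluing the covers.} For each $i$, take the $i$th pair of pants of
every tile. Along an edge of $H$, the $i$th coordinates of the two feet satisfy
$-y_i=x_ia_{1+\eta}$ with $|\eta|\le60\rho$. Glue the two cuffs by the
orientation-reversing isometry that puts the black marked foot at distance
$1+\eta$ ahead of the white one. Call the resulting surface $X_i'$.

\item {\bf Gluing the model.} Make the same gluings with numbered pants whose
cuffs all have length $2R$, and with $\eta=0$ on every edge. Call the resulting
surface $S$.
\end{enumerate}

The next three lemmas justify the first three steps. For $Y\in\Z\cT$, let
$\nu_c[Y]$ be the signed measure on $O(c)$ that puts mass $Y(T)$ at the foot of
each port of each tile $T$ with label $c$.

\begin{lemma}\label{lem:uniform}
We have $\partial Y^\circ=\bar\partial Y^\bullet$. For large $N$, all
coefficients of $Y^\circ$ and $Y^\bullet$ are positive, and all the measures
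$\nu_c[Y^\circ]$ and $\nu_c[Y^\bullet]$ are $3\rho$-uniform.
\end{lemma}

\begin{proof}
Given $j$, each of the six feet of a pair of pants is the marked foot of cuff
$j$ for exactly one numbering. Hence
\[
 \nu_c[\mu]=3m\;\nu_{\gamma_1}\otimes\dots\otimes\nu_{\gamma_k}
 \qquad\text{for }c=(\gamma_1,\dots,\gamma_k).
\]
This measure is $\rho$-uniform. Its mass $V$ is positive by
Lemma~\ref{lem:walks}, and is the same for $c$ and $\bar c$. Thus
$\partial\mu=\bar\partial\mu$, which gives the first claim. The coefficients of
$Y^\circ$ and $Y^\bullet$ are eventually positive because those of $\mu$ are
positive and $q$ is bounded.

Let $\nu$ be $\nu_c[Y^\circ]$ or $\nu_c[Y^\bullet]$. It differs from
$N\nu_c[\mu]$ by a signed measure whose total variation is at most some $B$
independent of $n$. Let $\beta>0$ be the Haar measure of an open $\rho$-ball in
$O(c)$, and let $A$ be finite and nonempty. If $N_{3\rho}(A)=O(c)$, there is
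nothing to check. Otherwise some point is at distance exactly $2\rho$ from $A$,
and the open $\rho$-ball about it lies in $N_{3\rho}(A)\setminus N_\rho(A)$.
Therefore
\[
 \nu(A)\le NV\bigl(\lambda(N_{3\rho}(A))-\beta\bigr)+B
 \le|\nu|\,\lambda(N_{3\rho}(A))+2B-NV\beta .
\]
It suffices that $NV\beta\ge2B$ for each of the finitely many labels.
\end{proof}

\begin{lemma}\label{lem:matching}
For large $N$ there is a matching with all errors at most $6\rho$.
\end{lemma}

\begin{proof}
The map $y\mapsto(-y)a_{-1}$ is an isometry $O(\bar c)\to O(c)$. By
Lemma~\ref{lem:uniform}, the measure $\nu_c[Y^\circ]$ and the image of
$\nu_{\bar c}[Y^\bullet]$ are $3\rho$-uniform and have equal mass. So one can be
transported onto the other with no mass moving farther than $6\rho$. This
verifies the hypothesis of Hall's marriage theorem.
\end{proof}

\begin{lemma}\label{lem:merge}
For large $N$ there is a matching with all errors at most $60\rho$ for which
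$H$ is connected.
\end{lemma}

\begin{proof}
To \emph{switch} two edges whose white ports have the same label is to exchange
their black ports. A cubic bipartite multigraph has no bridge. Switching edges
from two different components therefore merges those components and leaves the
others unchanged.

Cut each circle $O(\gamma)$ into arcs of length between $9\rho$ and $18\rho$.
This cuts each $O(c)$ into cells of diameter at most $18\rho$, each touching
fewer than $3^k$ others. Say that an edge lies in the cell containing its white
foot. Each cell contains a closed ball of radius $4\rho$. Under the transport
provided by $3\rho$-uniformity, all mass arriving in the concentric
$\rho$-ball comes from that cell. So the cell contains at least
$\beta\,|\nu_c[Y^\circ]|$ edges, which exceeds $3^k$ for large $N$.

Start with the matching of Lemma~\ref{lem:matching}. In a first round, as long
as some cell contains edges from different components, switch two such edges.
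The partner of a black port never leaves its original cell, so all errors stay
at most $24\rho$. Afterwards the edges of each cell lie in one component.

In a second round, go through the pairs of touching cells. If the two cells
belong to different components, switch one edge from each, choosing edges not
yet changed in this round. There are enough edges to do so. Each black port
changes partner at most once, and the foot of its partner moves by at most
$36\rho$. All errors are now at most $60\rho$.

Since $O(c)$ is connected, all white ports labeled $c$ now lie in one component.
If $c$ and $c'$ are adjacent in every coordinate, they label two ports of some
tile, and that tile occurs in white because $Y^\circ$ is positive. By
Lemma~\ref{lem:walks}, any two labels are joined by a sequence of such steps.
So all white tiles lie in one component, and $H$ is connected.
\end{proof}

\section{Analysis: Degree and Distortion}\label{sec:analysis}

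We now check the two conclusions of Theorem~\ref{thm:main}, starting with the
degree.

\begin{theorem}\label{thm:degree}
The surfaces $S$ and $X_i'$ have genus $n+1$, and $X_i'$ is a cover of $X_i$ of
degree $n/(g_i-1)$.
\end{theorem}

\begin{proof}
Each surface is closed and oriented, is connected because $H$ is, and consists
of $2n$ pairs of pants. Its Euler characteristic is therefore $-2n$. The gluings
of Step~4 commute with the maps to $X_i$. Since the glued cuffs map to $\gamma$
and $\bar\gamma$, their pants lie on opposite sides. Thus $X_i'\to X_i$ is a
local isometry of closed surfaces, hence a covering, and its degree is the ratio
of the Euler characteristics.
\end{proof}

\subsection{Quasiconformal Distortion}

Theorem~\ref{thm:KMshape} specifies the shears of its target only modulo $R$,
while the cuffs have length $2R$. It could therefore send different $X_i'$ to
surfaces that differ by half-twists. The marked feet let us rule this out.

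\begin{theorem}\label{thm:distortion}
Each $X_i'$ admits a $K$-quasiconformal homeomorphism onto $S$.
\end{theorem}

\begin{proof}
Since $60\rho\le\varepsilon/R$, Theorem~\ref{thm:KMshape} gives a
$K$-quasiconformal map $\Phi:X_i'\to S'$, where $S'$ has half-lengths $R$ and
shears $1$. Use $\Phi$ to number the cuffs of the pants of $S'$. It suffices to
show that along each cuff of $S'$ the black marked foot is at distance $1$ ahead
of the white one, for then $S'$ is isometric to $S$.

Lift a cuff of $X_i'$ to a geodesic $C\subset\Hy$. Lift the seams through its
two marked feet so that they leave $C$, on opposite sides, at signed distance
$t=1+\eta$ from each other. Let their lengths be $s_1,s_2$. They end on lifts
$A_1,A_2$ of other cuffs, and the formula for a crossed right-angled hexagon
gives
\begin{equation}\label{eq:hexagon}
 \cosh d(A_1,A_2)=\cosh s_1\cosh s_2+\sinh s_1\sinh s_2\cosh t .
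\end{equation}
Seams of good pants have length $O(e^{-R/2})$. Hence
$d(A_1,A_2)=O(e^{-R/2})$, with an absolute constant.

The boundary values of a lift of $\Phi$ carry $C,A_1,A_2$ to geodesics
$C',A_1',A_2'$. The common perpendiculars from $C'$ to $A_1'$ and $A_2'$ are
lifts of the corresponding seams of $S'$, so they leave $C'$ at a signed
distance $t'\in1+R\Z$ from each other. Their common length $s$ satisfies
$\cosh s=\cosh R/(\cosh R-1)$, so $\sinh^2s=(4+o(1))e^{-R}$. If $t'\ne1$, then
$|t'|\ge R-1$, and \eqref{eq:hexagon} gives
$\cosh d(A_1',A_2')\ge1+2/e-o(1)$.

The endpoints of two disjoint geodesics make $\Hy$ a conformal quadrilateral.
With the sides suitably ordered, its modulus is a decreasing function of the
distance between the geodesics, and tends to infinity as that distance tends to
zero. The lift of $\Phi$ changes this modulus by a factor of at most $K\le2$.
The two estimates above are thus incompatible once $R$ exceeds an absolute
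constant, and so $t'=1$.
\end{proof}

Theorems~\ref{thm:degree} and~\ref{thm:distortion} give
Theorem~\ref{thm:main}, once we have proved Lemma~\ref{lem:walks} and
Theorem~\ref{thm:increment}.

\section{Integral Analysis: Finding the Increment}\label{sec:integral}

This section is independent of Theorems~\ref{thm:KMshape}
and~\ref{thm:KMweights}, and its only dynamical input is~\eqref{eq:mixing}. We
first work on one surface $X$, where we produce enough good pants to classify
the functions with constant sum over cuffs. We then pass to $k$ surfaces.

\medskip\noindent{\bf Third Connections.} For $\ell\in[R-1,R+1]$, define
$h=h(\ell)$ by $\sinh(h/2)\sinh(\ell/2)=\cosh R$. Then $h\ge R-1$ for large
$R$. The following lemma is a version of a construction
in~\cite[Section 3]{KM15}.

\begin{lemma}\label{lem:third}
There is an absolute constant $C_0\ge1$ such that the following holds for all
small $\delta>0$ and all $R$ large in terms of $\delta$ and $X$. Let $x,y\in W$
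and $\ell\in[R-1,R+1]$, and let $\tilde x\in G$ lift $x$.
\begin{enumerate}
\item There is $b_3\in B_\delta\, ra_hr\,B_\delta$ with $xb_3=y$.
\item Given such a $b_3$, let $b_1\in B_\delta a_\ell B_\delta$ and
$b_2\in B_\delta a_{-\ell}B_\delta$ satisfy $xb_1=xb_2=y$. Then the elements
$\tilde xb_jb_{j+1}^{-1}\tilde x^{-1}\in\Lambda$, for $j=1,2,3$ modulo $3$,
represent the cuffs of a pair of pants in $X$. Their half-lengths are within
$C_0\delta$ of $\ell,R,R$ respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first claim, apply \eqref{eq:mixing} to $xr$ and $yr^{-1}$, and use that
$r$ normalizes $B_\delta$.

For the second, consider first the unperturbed triple
$(b_1,b_2,b_3)=(a_\ell,a_{-\ell},ra_hr)$. In the hyperbolic pair of pants with
half-lengths $\ell,R,R$, take the simple arc that meets the first cuff
orthogonally at both ends. It bisects that cuff, and it has length $h$ by the
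formula for a right-angled pentagon. The arc and the two halves of the cuff form
a spine. Moving a tangent vector of the cuff from one end of the arc to the
other along the three edges of this spine multiplies it by $a_\ell$,
$a_{-\ell}$ and $ra_hr$. So the three elements $b_jb_{j+1}^{-1}$ are the
holonomies of the oriented cuffs.

Now move the factors from $B_\delta$ continuously from $1$ to their given
values. Since $a_{-\ell}=r^2a_\ell r^2$, each $b_jb_{j+1}^{-1}$ or its inverse is
conjugate to $a_sua_tv$, where $s,t\in\{\ell,h\}$ and where $u,v$ stay within
$O(\delta)$ of one of $1,r,r^{-1}$. We have
\[
 |\tr(a_sua_tv)|=e^{(s+t)/2}\bigl(|u_{11}v_{11}|+O(e^{-R})\bigr),
\]
and $|u_{11}v_{11}|$ stays within $O(\delta)$ of $1$ or of $1/2$. Hence the
three elements remain hyperbolic, and their half-lengths change by
$O(\delta+e^{-R})=O(\delta)$.

If $U,V\in\mathrm{SL}_2(\R)$ and $UV$ are hyperbolic, then $U,V,(UV)^{-1}$ are
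the boundary holonomies of a hyperbolic pair of pants exactly when
$\tr U\,\tr V\,\tr UV<0$; see~\cite[Section 4]{Gol09}. This sign is constant
along our deformation, and so is the orientation of the pants. After conjugation
by $\tilde x$ the final group lies in $\Lambda$, and its convex core is the
required pair of pants in $X$.
\end{proof}

Fix $\delta<\varepsilon/C_0$, small enough for Lemma~\ref{lem:third} and smaller
than a tenth of the injectivity radius of $W$. Take $R$ large enough for
\eqref{eq:mixing} to hold with $t=R$, and for Lemma~\ref{lem:third} to hold with
both $\delta$ and $\delta/(4C_0)$. Call a curve \emph{central} if its length
differs from $2R$ by less than $\delta$.

For $p=(x,y)\in W\times W$, put $p^*=(y,x)$ and
\[
 E(p)=\{w\in W:\ d(w,x)<\delta,\ d(wa_R,y)<\delta\}.
\]
This set is nonempty by \eqref{eq:mixing}. For $w\in E(p)$, let $\sigma_p(w)$ be
the path in $W$ that goes from $x$ to $w$ by the shortest route, follows the
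flow for time $R$, and then goes to $y$ by the shortest route. For $w\in E(p)$
and $z\in E(p^*)$ we obtain a loop $\sigma_p(w)\sigma_{p^*}(z)$. Let
$L_p(w,z)\in H_1(W;\Z)$ be its class, and let $\gamma_p(w,z)$ be the free
homotopy class of its projection to $X$. Both are locally constant on the open
set of admissible triples $(p,w,z)$, and both are unchanged when $(p,w,z)$ is
replaced by $(p^*,z,w)$.

The path $\sigma_p(w)$ and the reverse of $\sigma_{p^*}(z)$ determine elements
$b_1$ and $b_2$ as in Lemma~\ref{lem:third}, with $\ell=R$. Choose one $b_3$ for
each $p$. The lemma gives a good pair of pants with cuffs
\begin{equation}\label{eq:cuffs}
 \gamma_p(w,z),\qquad\gamma'_p(w),\qquad\gamma''_p(z),
\end{equation}
where the second cuff does not depend on $z$ and the third does not depend on
$w$. Every central curve $\gamma$ occurs as a first cuff. Indeed, if
$w\in O(\gamma)$, $z=wa_R$ and $p=(w,z)$, then
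\begin{equation}\label{eq:central}
 \gamma_p(w,z)=\gamma,\qquad L_p(w,z)=[\gamma].
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:walks}]
Good curves exist by \eqref{eq:cuffs}. Let $\gamma$ be one, of half-length
$\ell$. Apply Lemma~\ref{lem:third} with $\delta/(4C_0)$ in place of $\delta$,
taking $x\in O(\gamma)$, $y=xa_\ell$, $b_1=a_\ell$ and $b_2=a_{-\ell}$. This
shows that $\gamma$ is a cuff of a good pair of pants whose other two cuffs are
central.

By \eqref{eq:cuffs}, the component of $\gamma_p(w,z)$ in the adjacency graph
depends on neither $z$ nor $w$. It is therefore a locally constant function of
$p$, and so is constant, since $W\times W$ is connected. By \eqref{eq:central}
this component contains every central curve, and hence every good curve.
Finally, the cuffs of a good pair of pants form a closed walk of length $3$. A
connected graph with an odd closed walk has walks of every large length between
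any two vertices.
\end{proof}

The first paragraph of this proof, applied to a central $\gamma$, also shows
that some good pair of pants has three central cuffs.

\medskip\noindent{\bf Functions with Constant Sum.} The next lemma is the key
step. No division occurs in its proof, so the group $M$ may have torsion.

\begin{lemma}\label{lem:cohomology}
Let $M$ be an abelian group, and suppose $\omega:\Gamma(X)\to M$ has the same
sum over the cuffs of every good pair of pants. Then there are a homomorphism
$\alpha:H_1(W;\Z)\to M$ and an element $\tau\in M$ such that
$\omega(\gamma)=\alpha([\gamma])+\tau$ for every central curve $\gamma$.
\end{lemma}

\begin{proof}
For $w,w'\in E(p)$, choose $z\in E(p^*)$ and put
\[
 \Delta_p(w,w')=\omega(\gamma_p(w,z))-\omega(\gamma_p(w',z)).
\]
By \eqref{eq:cuffs} this equals
$\omega(\gamma'_p(w'))-\omega(\gamma'_p(w))$, so it does not depend on $z$. (This
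is the mechanism of the square lemmas of~\cite{KM15}.) The defining formula
shows that $\Delta_p(w,w')$ is locally constant in $(p,w,w')$ and that
$\Delta_p(w,w')+\Delta_p(w',w'')=\Delta_p(w,w'')$.

Let $\mathcal E$ be the set of pairs $(p,\varphi)$, where $p\in W\times W$ and
$\varphi:E(p)\to M$ satisfies
\[
 \varphi(w)-\varphi(w')=\Delta_p(w,w')\qquad\text{for all }w,w'\in E(p).
\]
The group $M$ acts simply transitively on each fiber of
$\mathcal E\to W\times W$ by adding constants. The open sets
$U_w=\{p:w\in E(p)\}$ cover $W\times W$, and over $U_w$ the map
$(p,\varphi)\mapsto(p,\varphi(w))$ identifies $\mathcal E$ with $U_w\times M$.
The transition functions $\Delta_p(w,w')$ are locally constant. So these charts
make $\mathcal E$ a principal covering space, possibly disconnected, with
discrete group $M$. Since $M$ is abelian, its monodromy along a loop
$(\xi_1,\xi_2)$ in $W\times W$ has the form $\alpha(\xi_1)+\alpha'(\xi_2)$, for
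homomorphisms $\alpha,\alpha':H_1(W;\Z)\to M$.

Put $e(w)=(w,wa_R)$, so that $w\in E(e(w))$. For a path $\xi$ in $W$, the path
$e\circ\xi$ has a distinguished lift $(e(\xi(t)),\varphi_t)$, specified by
$\varphi_t(\xi(t))=0$. This lift is continuous: for $t$ near $t_0$, its
coordinate in the chart of $w=\xi(t_0)$ is $\Delta_{e(\xi(t))}(w,\xi(t))=0$, by
local constancy. If $\xi$ is a loop, then the lift is a loop. As $\xi a_R$ is
homotopic to $\xi$, we conclude that $\alpha'=-\alpha$.

Now let $w,w'\in E(p)$, and choose a path $\xi$ in $W$ from $w$ to $w'$. Let
$(\xi_1,\xi_2)$ be the loop that goes from $p$ to $e(w)$ by shortest paths,
follows $e\circ\xi$, and returns from $e(w')$ to $p$ by shortest paths. Its
first part lies in $U_w$ and its last part in $U_{w'}$. Hence the lift that
starts at the function vanishing at $w$ ends at the function vanishing at $w'$.
The second function minus the first is the constant $\Delta_p(w,w')$, so
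\[
 \Delta_p(w,w')=\alpha(\xi_1)-\alpha(\xi_2).
\]
The rectangle $(t,s)\mapsto\xi(t)a_s$, with $0\le s\le R$, shows that
$\xi_1\,\sigma_p(w')$ is homotopic to $\sigma_p(w)\,\xi_2$ with endpoints fixed.
Thus $\xi_1-\xi_2$ has homology class $L_p(w,z)-L_p(w',z)$. It follows that
\[
 \omega(\gamma_p(w,z))-\alpha(L_p(w,z))
\]
does not depend on $w$. By the symmetry $(p,w,z)\leftrightarrow(p^*,z,w)$, it
does not depend on $z$ either. It is then a locally constant function of $p$,
and so equals a constant $\tau$. Now apply \eqref{eq:central}.
\end{proof}

\medskip\noindent{\bf Several Surfaces.} We return to $X_1,\dots,X_k$, with
$\delta$ and $R$ chosen to suit all of them. Because the pants in a tile are
numbered independently, no obstruction can involve two surfaces jointly.

\begin{lemma}\label{lem:separate}
Let $M$ be an abelian group, and suppose $\omega:\cC\to M$ has the same sum over
the ports of every tile. Then
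$\omega(\gamma_1,\dots,\gamma_k)=\sum_i\omega_i(\gamma_i)$, where each
$\omega_i:\Gamma(X_i)\to M$ has the same sum over the cuffs of every good pair
of pants in $X_i$.
\end{lemma}

\begin{proof}
Fix $i$, and write a label as $(\gamma,t)$, where $\gamma\in\Gamma(X_i)$ and $t$
lists the other coordinates. Let $\gamma,\gamma'$ be adjacent, and let $t,t'$ be
adjacent in every coordinate. Some tile has its first two ports labeled
$(\gamma,t)$ and $(\gamma',t')$. Exchanging the numbers $1$ and $2$ in its $i$th
pair of pants gives a tile with the same third label. Comparing the two sums,
\[
 \omega(\gamma,t)-\omega(\gamma',t)=\omega(\gamma,t')-\omega(\gamma',t').
\]
By Lemma~\ref{lem:walks} this identity extends first to all $t,t'$ and then to
all $\gamma,\gamma'$. So the effect of changing one coordinate does not depend
on the others, which gives $\omega=\sum_i\omega_i$. Varying only the $i$th pair
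of pants of a tile shows that $\omega_i$ has constant sum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:increment}]
Let $M$ be the quotient of $\Z\oplus\Z\cC$ by the subgroup generated by the
elements $(1,-\partial T)$ and $(0,\bar\partial T)$, for $T\in\cT$. Let $\kappa$
be the class of $(1,0)$, and let $\omega(c)$ be the class of $(0,c)$. For every
tile $T$,
\begin{equation}\label{eq:relations}
 \sum_j\omega(c_j(T))=\kappa,\qquad
 \sum_j\omega\bigl(\overline{c_j(T)}\bigr)=0 .
\end{equation}
By Lemmas~\ref{lem:separate} and~\ref{lem:cohomology}, there are homomorphisms
$\alpha_i:H_1(T^1X_i;\Z)\to M$ and an element $\tau\in M$ such that
\[
 \omega(\gamma_1,\dots,\gamma_k)=\sum_i\alpha_i([\gamma_i])+\tau
\]
whenever all the $\gamma_i$ are central. Choose a tile all of whose cuffs are
central. Their reverses are central too. Subtracting the two equations in
\eqref{eq:relations} and using \eqref{eq:topology}, we get
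\[
 \kappa=-2\sum_i\alpha_i(f_i),
\]
where $f_i$ is the fiber class of $T^1X_i$. Since $2g_i-2$ divides $2m$, we have
$2mf_i=0$ for every $i$. Hence $m\kappa=0$.

By the definition of $M$, this means that
\[
 (m,0)=(|Z^\circ|,-\partial Z^\circ)+(0,\bar\partial Z^\bullet)
\]
for some $Z^\circ,Z^\bullet\in\Z\cT$. Thus $|Z^\circ|=m$ and
$\partial Z^\circ=\bar\partial Z^\bullet$. Summing coefficients in the last
equation gives $3|Z^\circ|=3|Z^\bullet|$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Compact Families and Fuchsian Groups}\label{sec:applications}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
By compactness there are $X_1,\dots,X_k\in\mathcal K$ such that every
$X\in\mathcal K$ admits a $\sqrt K$-quasiconformal homeomorphism onto some
$X_i$. Apply Theorem~\ref{thm:main} to these surfaces, with $\sqrt K$ in place
of $K$ and with $n=d(g-1)$. Pulling $X_i'$ back to $X$ gives a cover of degree
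$d$ that is $\sqrt K$-quasiconformal to $X_i'$, and hence $K$-quasiconformal to
$S$.
\end{proof}

Torsion places further restrictions on the genus of a surface subgroup. Even
then, asking the subgroups to be nearly conjugate excludes only finitely many
more genera.

\begin{theorem}\label{thm:fuchsian}
Let $\Lambda_1,\dots,\Lambda_k$ be cocompact lattices in $\mathrm{PSL}_2(\R)$,
and let $K>1$. For all sufficiently large $g$, if each $\Lambda_i$ contains a
closed surface subgroup of genus $g$, then these subgroups can be chosen to be
pairwise conjugate by $K$-quasiconformal homeomorphisms of $\Hy$.
\end{theorem}

\begin{proof}
Edmonds, Ewing and Kulkarni~\cite{EEK82} proved that the finite indices of
torsion-free subgroups of $\Lambda_i$ are exactly the multiples of one integer
$d_i$. Let $X_i$ be the surface given by a torsion-free subgroup of index $d_i$,
and let $g_i$ be its genus. Comparing areas, a surface subgroup of genus $g$ has
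index $d_i(g-1)/(g_i-1)$, so $g_i-1$ divides $g-1$. Apply
Theorem~\ref{thm:main} to $X_1,\dots,X_k$, with $\sqrt K$ in place of $K$ and
with $n=g-1$, and lift the resulting maps to $\Hy$.
\end{proof}

\section{Open Questions}

\noindent{\bf Rate of Convergence.} We have no bound on the coefficients of the
increment, and therefore none on the threshold in Theorem~\ref{thm:main}.
Luo's theorem~\cite{Luo26} gives $D_d(X,Y)\le d^{-c}$ for some $c>0$ and
infinitely many $d$. Does such a bound hold for all large $d$?

\medskip\noindent{\bf Prescribed Monodromy.} Theorem~\ref{thm:main} allows the
degree to be any large power of $2$, but does not control the monodromy group.
Can both covers be obtained as towers of double covers?

\begin{thebibliography}{99}

\bibitem{Bow04} L.~Bowen.
Weak forms of the Ehrenpreis conjecture and the surface subgroup conjecture.
arXiv:math/0411662, 2004.

\bibitem{Bus92} P.~Buser.
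\emph{Geometry and Spectra of Compact Riemann Surfaces}. Birkh\"auser, 1992.

\bibitem{EEK82} A.~L.~Edmonds, J.~H.~Ewing and R.~S.~Kulkarni.
Torsion free subgroups of Fuchsian groups and tessellations of surfaces.
\emph{Invent. Math.} 69 (1982), 331--346.

\bibitem{Ehr70} L.~Ehrenpreis.
Cohomology with bounds. In \emph{Symposia Mathematica IV}, Academic Press, 1970.

\bibitem{Gol09} W.~M.~Goldman.
Trace coordinates on Fricke spaces of some simple hyperbolic surfaces.
In \emph{Handbook of Teichm\"uller Theory II}, European Mathematical Society,
2009.

\bibitem{KM12} J.~Kahn and V.~Markovi\'c.
Immersing almost geodesic surfaces in a closed hyperbolic three manifold.
\emph{Ann. of Math.} 175 (2012), 1127--1190.

\bibitem{KM15} J.~Kahn and V.~Markovi\'c.
The good pants homology and the Ehrenpreis conjecture.
\emph{Ann. of Math.} 182 (2015), 1--72. Numbering as in arXiv:1101.1330.

\bibitem{Lei82} F.~T.~Leighton.
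Finite common coverings of graphs.
\emph{J. Combin. Theory Ser. B} 33 (1982), 231--238.

\bibitem{Liu19} Y.~Liu.
Immersing quasi-Fuchsian surfaces of odd Euler characteristic in closed
hyperbolic 3-manifolds. \emph{J. Differential Geom.} 111 (2019).
arXiv:1603.07069.

\bibitem{LM15} Y.~Liu and V.~Markovi\'c.
Homology of curves and surfaces in closed hyperbolic 3-manifolds.
\emph{Duke Math. J.} 164 (2015). arXiv:1309.7418.

\bibitem{Luo26} Q.~Luo.
The effective Ehrenpreis conjecture. arXiv:2601.02710, 2026.

\end{thebibliography}

\end{document}
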